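\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{nonumbertheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\bt}[1]{b^{(2)}_{#1}}

\title{Local quasi-convexity and effective coherence of groups discriminated by a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a cubulated hyperbolic group $\Gamma$ is locally quasi-convex if and only if all finitely generated groups discriminated by $\Gamma$ are effectively coherent. The forward implication holds for every hyperbolic group, which removes the torsion-free hypothesis from a theorem of Bumagin and Macdonald. For the converse, we show that iterated doubles of an algebraically fibred subgroup of $\Gamma$ simulate a reversible counter machine. The same construction gives a one-relator group, and a hyperbolic free-by-cyclic group, which have undecidable subgroup membership problem and are coherent but not effectively coherent.
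\end{abstract}

\tableofcontents

\section{Introduction}

A group $G$ is \emph{coherent} when each of its finitely generated subgroups has a finite presentation. It is \emph{effectively coherent} when some algorithm finds such a presentation from a finite list of generators of the subgroup.

Free groups, limit groups and locally quasi-convex hyperbolic groups are effectively coherent. Bridson and Wilton \cite{BrW11} constructed groups in which presentations of finitely presentable subgroups cannot be computed, but among coherent groups the problem is less well understood. Free-by-cyclic groups are coherent \cite{FH99}, as are one-relator groups \cite{JL}. For both classes, effective coherence and decidability of the subgroup membership problem have been open (see \cite{Lin25} and \cite{GL26}).

We are concerned with groups \emph{discriminated} by a hyperbolic group $\Gamma$, meaning that every finite subset is mapped injectively by some homomorphism to $\Gamma$. A finitely generated group with this property is called a \emph{$\Gamma$-limit group}. Bumagin and Macdonald \cite{BM13} proved that all $\Gamma$-limit groups are effectively coherent if $\Gamma$ is torsion-free and locally quasi-convex. When $\Gamma$ has torsion they treat certain iterated amalgams, and point out that the embedding theorem needed to reach all $\Gamma$-limit groups is missing. Later work includes an enumeration of limit groups over any torsion-free hyperbolic group \cite{GW16}, and algorithms for relatively quasi-convex subgroups of relatively hyperbolic groups \cite{KMW17,Car22}.

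We examine both hypotheses of the Bumagin--Macdonald theorem. The first can be dropped. As for the second, one might hope to assume only that $\Gamma$ is effectively coherent. This fails for every closed hyperbolic $3$-manifold group. In fact, local quasi-convexity is necessary whenever $\Gamma$ is \emph{cubulated}, that is, acts properly and cocompactly on a CAT(0) cube complex.

Call a group \emph{fibred} if it has the form $N\rtimes\Z$ with $N$ infinite and finitely generated. The following statement collects our results.

\begin{nonumbertheorem}
Let $\Gamma$ be a hyperbolic group, possibly with torsion.
\begin{enumerate}[(i)]
\item If $\Gamma$ is locally quasi-convex, then every $\Gamma$-limit group $G$ is effectively coherent. A single algorithm, whose input is a presentation of $G$ and a finite subset of $G$, serves for all $\Gamma$ and $G$ (Theorem~\ref{Thm:Positive}).
\item If $\Gamma$ has a fibred subgroup $K$, then some $\Gamma$-limit group $G$ is not effectively coherent and has a finitely generated subgroup with undecidable membership problem. If $K$ is hyperbolic, or coherent, then so is $G$ (Theorem~\ref{Thm:Negative}).
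\item If $\Gamma$ is cubulated, then all $\Gamma$-limit groups are effectively coherent if and only if $\Gamma$ is locally quasi-convex (Theorem~\ref{Thm:Equivalence}).
\end{enumerate}
Moreover, each of the following coherent groups fails to be effectively coherent and has a finitely generated free subgroup with undecidable membership problem:
\begin{enumerate}[(i)]\setcounter{enumi}{3}
\item the one-relator group $\gp{a,z\mid [a,z^{2}az^{-2}]}\cong F_{3}\rtimes\Z$ (Corollary~\ref{Cor:OneRelator});
\item a hyperbolic group of the form $F_{30}\rtimes\Z$ (Corollary~\ref{Cor:FreeByCyclic}).
\end{enumerate}
\end{nonumbertheorem}

We have not been able to remove the word `cubulated' from (iii). By (i) and (ii), a counterexample would be a coherent, non-cubulated hyperbolic group which is not locally quasi-convex and has no fibred subgroup. We also do not extend the embedding, recognition and enumeration algorithms of \cite{BM13} to groups with torsion.

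The argument of \cite{BM13} rests on the \emph{power coset membership problem}: does a non-zero power of a given element lie in a given coset of a finitely generated subgroup? In \S\ref{Sec:Collatz} we make this problem undecidable. We let a group act on $\Z$, with finitely generated point stabilizers, so that one element acts as a Collatz-type permutation with a non-recursive orbit. Doubling the group along that element turns questions about the orbit into questions about subgroups.

The closest earlier construction is due to Kazachkov \cite{Kaz26}. He encodes a counter machine by pairs of arithmetic progressions in the right-angled Artin group on a path with four vertices, and obtains an undecidable product $VF$ of subgroups in which $F$ is free of rank two. An HNN extension over $F$ then gives undecidable membership in the pentagon group, which is incoherent. Here the machine is reversible, so a \emph{cyclic} subgroup can take the place of $F$. This is what preserves coherence, hyperbolicity and discrimination by $\Gamma$.

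Parts (i)--(iii) are proved in \S\ref{Sec:Main}. For (i) we replace the missing embedding theorem by an induction based on the work of Reinfeldt and Weidmann \cite{RW19}. For (iii) we show that a coherent cubulated hyperbolic group either is locally quasi-convex or has a fibred subgroup. This relies on theorems of Kielak \cite{Kie20}, Fisher \cite{Fis24}, Linton \cite{Lin25}, and Fisher, Linton and S\'anchez-Peralta \cite{FLS26}.

\section{Power coset membership and Collatz permutations}\label{Sec:Collatz}

Groups act on $\Z$ on the right. We write $A'$ for a second copy of a group $A$, and $g'$ for the copy of $g\in A$.

\subsection{A permutation with a non-recursive orbit}

\begin{definition}
Let $Q$ be a finite set of \emph{states}. A \emph{Collatz map} is a partial injection of $Q\times\Z$ given by finitely many \emph{rules}
\[
(q,d+mk)\mapsto(r,e+nk)\qquad(k\in\Z),
\]
where $m,n\geq1$, which have pairwise disjoint domains and pairwise disjoint images. A \emph{Collatz permutation} is a Collatz map with one state which is a bijection of $\Z$.
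\end{definition}

Conway \cite{Con72} showed that such rules, without the condition on images, simulate arbitrary computations. To obtain injectivity we use Bennett's method of recording and then erasing the history of a computation \cite{Ben73}, which Morita adapted to counter machines \cite{Mor96}. We give the details because we need a statement about one fixed orbit.

\begin{theorem}\label{Thm:Collatz}
There is a Collatz permutation with a non-recursive orbit.
\end{theorem}

\begin{proof}
An \emph{instruction} has the form $(q,x)\mapsto(r,\lambda x)$, where $\lambda$ is a positive rational and $x$ is subject to finitely many conditions of divisibility or non-divisibility which ensure $\lambda x\in\Z$. It is a finite union of rules. A \emph{program} is a Collatz map with two distinguished states $\mathrm{in}\neq\mathrm{out}$, such that no rule enters $\mathrm{in}$ and no rule leaves $\mathrm{out}$. It \emph{performs} $x\leadsto y$ if $(\mathrm{out},y)$ is a forward iterate of $(\mathrm{in},x)$. Programs can be concatenated, and can be reversed by inverting every rule.

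For coprime $u,v>1$, let $T(u,v)$ be the program
\[
\begin{array}{ll}
(\mathrm{in},x)\mapsto(q,x) & \text{if } v\nmid x,\\
(q,x)\mapsto(q,vx/u) & \text{if } u\mid x,\\
(q,x)\mapsto(\mathrm{out},x) & \text{if } u\nmid x.
\end{array}
\]
It performs $u^{j}w\leadsto v^{j}w$ whenever $j\geq0$ and neither $u$ nor $v$ divides $w$.

\emph{Recording the history.} Let $g$ be a partial recursive function. Take a counter machine that computes $g$ and clears its other counters \cite{Min67}, and store the counters as exponents of the primes $2,11,13,\ldots$. We get instructions $I_{1},\ldots,I_{s}$ with disjoint domains, none entering $\mathrm{in}$ or leaving $\mathrm{out}$, which lead from $(\mathrm{in},2^{n})$ to $(\mathrm{out},2^{g(n)})$ whenever $g(n)$ is defined. They do not involve the primes $3,5,7$. Their images may overlap.

For each state $r\neq\mathrm{in}$, attach a copy of `$T(3,5^{s+1})$ followed by $T(5,3)$', with output state $r$ and a new input state $r^{*}$. If $I_{i}$ is $(q,x)\mapsto(r,\lambda x)$, replace it by
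\[
(q,x)\mapsto(r^{*},5^{i}\lambda x),
\]
subject to the old conditions and to $5\nmid x$. The exponent of $5$ now distinguishes the images, so we have a program $P_{g}$. A step $x\mapsto\lambda x$ of the computation, made by $I_{i}$, has become a sequence of steps from $3^{h}x$ to $3^{(s+1)h+i}\lambda x$. Hence $P_{g}$ performs
\[
2^{n}7^{m}\leadsto2^{g(n)}3^{h(n)}7^{m}\qquad(m\geq0),
\]
where $h(n)$ does not depend on $m$.

\emph{Erasing the history.} Let $C_{g}$ be the concatenation of $P_{g}$, $T(2,5)$, $T(5,14)$ and the reverse of $P_{g}$. It performs $2^{n}\leadsto2^{n}7^{g(n)}$. The concatenation of $T(2,5)$, $T(7,2)$ and $T(5,7)$ exchanges the exponents of $2$ and $7$. If $g$ is injective then $g^{-1}$ is partial recursive, and $C_{g}$ followed by the exchange and the reverse of $C_{g^{-1}}$ performs
\[
2^{n}\leadsto2^{n}7^{g(n)}\leadsto2^{g(n)}7^{n}\leadsto2^{g(n)}.
\]

\emph{Closing the loop.} Let $S\subset\mathbb N$ be recursively enumerable but not recursive, and let $\sigma:\Z\to S$ be a computable bijection. Apply the above to the function $g(\sigma(i))=\sigma(i+1)$, then identify $\mathrm{in}$ with $\mathrm{out}$. The result is a Collatz map $f_{0}$. It has a bi-infinite trajectory whose points in the state $\mathrm{in}$ are exactly the $(\mathrm{in},2^{n})$ with $n\in S$. This trajectory is not recursive.

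Now double the set of states. Send $(\omega,+)$ to $(\omega f_{0},+)$ if $\omega f_{0}$ is defined, and to $(\omega,-)$ otherwise. Send $(\omega,-)$ to $(\omega f_{0}^{-1},-)$ if $\omega f_{0}^{-1}$ is defined, and to $(\omega,+)$ otherwise. This is a bijection, and the trajectory above gives one of its orbits. It is a Collatz map because finite unions of residue classes are closed under complement. Finally, number the states $0,\ldots,l-1$ and identify $(q,x)$ with $q+lx\in\Z$.
\end{proof}

\subsection{Actions of graphs of groups on $\Z$}

For the rest of the paper, fix a permutation $f$ as in Theorem~\ref{Thm:Collatz} and a non-recursive orbit $O$. Let the rules of $f$ be $d_{i}+m_{i}k\mapsto e_{i}+n_{i}k$, let $M>0$ be a common multiple of all the $m_{i}$ and $n_{i}$, and put
\[
\alpha:x\mapsto x+M,\qquad\beta=f\alpha f^{-1}.
\]

\begin{lemma}\label{Lem:Commute}
The permutations $\alpha$ and $\beta$ preserve each class $d_{i}+m_{i}\Z$, and $\beta$ acts on it as translation by $Mm_{i}/n_{i}$. In particular, $\alpha$ and $\beta$ commute.
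\end{lemma}

\begin{proof}
The map $f\alpha$ sends $d_{i}+m_{i}k$ to $e_{i}+n_{i}(k+M/n_{i})$, and $f^{-1}$ sends this to $d_{i}+m_{i}(k+M/n_{i})$. The classes $d_{i}+m_{i}\Z$ partition $\Z$.
\end{proof}

\begin{lemma}\label{Lem:Stabilizers}
Let the fundamental group $A$ of a finite graph of groups act on $\Z$. Suppose that each edge group has finitely many orbits, and that point stabilizers in the vertex groups are finitely generated. Then each point stabilizer $H\leq A$ is finitely generated. If, further, the edge groups act freely and point stabilizers in the vertex groups are free, then $H$ is free.
\end{lemma}

\begin{proof}
For an edge group $A_{e}$, the double cosets $H\backslash A/A_{e}$ correspond to the $A_{e}$-orbits within one $A$-orbit, so they are finite in number. Thus $H$ acts cocompactly on the Bass--Serre tree. Its vertex and edge stabilizers are conjugate to point stabilizers in the vertex and edge groups of $A$. Both claims follow.
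\end{proof}

\subsection{From cosets to subgroups}

We write $b_{1}$ for the torsion-free rank of the abelianization. It can be computed from any finite presentation.

\begin{theorem}\label{Thm:Doubling}
Let a finitely generated group $A$ act on $\Z$ with finitely generated point stabilizers. Suppose that $a\in A$ acts as $\alpha$, and that $E\leq A$ is a virtually cyclic subgroup whose image in $\mathrm{Sym}(\Z)$ is $\gp{f}$. Put $G=A\ast_{E=E'}A'$ and $w_{k}=a^{k}(a')^{-k}$. Then for some point stabilizer $H\leq A$, the subgroup $L=\gp{H,H'}$ has the following properties:
\begin{enumerate}[(i)]
\item $H\cap E$ is finite and $L=H\ast_{H\cap E}H'$;
\item the set $\{k\in\Z\mid w_{k}\in L\}$ is not recursive;
\item the function $k\mapsto b_{1}(\gp{L,w_{k}})$ is not computable.
\end{enumerate}
In particular, $G$ is not effectively coherent.
\end{theorem}

\begin{proof}
Some residue class modulo $M$ meets $O$ in a non-recursive set. Choose $x_{0}$ in this set, let $H$ be its stabilizer, and put $x_{k}=x_{0}+kM$ and $L_{k}=\gp{L,w_{k}}$. Then $a^{k}\in HE$ if and only if $x_{k}\in O$, and this condition on $k$ is undecidable. The group $H\cap a^{k}Ea^{-k}$ is conjugate to the stabilizer of $x_{k}$ in $E$, so it is finite whenever the $f$-orbit of $x_{k}$ is infinite. In particular $H\cap E$ is finite, and the normal form theorem for amalgams gives (i).

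If $a^{k}=he$ with $h\in H$ and $e\in E$, then $w_{k}=h(h')^{-1}\in L$.

Suppose instead that $a^{k}\notin HE$, and put $g_{1}=1$, $g_{2}=a^{k}$. Form a graph of groups with vertex groups $H,H'$ and two edges $y_{1},y_{2}$, where $y_{i}$ identifies $H\cap g_{i}Eg_{i}^{-1}$ with its copy in $H'$. Sending $y_{i}$ to $g_{i}(g_{i}')^{-1}$ maps its fundamental group onto $L_{k}$. A loop $h_{0}\,y_{i_{1}}\,h_{1}'\,y_{i_{2}}^{-1}\,h_{2}\cdots y_{i_{l}}^{-1}\,h_{l}$ is sent to
\[
(h_{0}g_{i_{1}})\,(g_{i_{1}}^{-1}h_{1}g_{i_{2}})'\,(g_{i_{2}}^{-1}h_{2}g_{i_{3}})\cdots(g_{i_{l}}^{-1}h_{l}).
\]
Since $Hg_{1}E\neq Hg_{2}E$, an interior syllable $g_{i}^{-1}hg_{j}$ lies in $E$ only if $i=j$ and $h$ lies in the edge group of $y_{i}$. Reduced loops of positive length therefore have non-trivial image, and the map is injective. (In the language of \cite{KWM05}, the graph is folded.) Thus $L_{k}$ is an HNN extension of $L$ over $H\cap a^{k}Ea^{-k}$ with stable letter $w_{k}$. In particular $w_{k}\notin L$, which proves (ii). If in addition the orbit of $x_{k}$ is infinite, then $b_{1}(L_{k})=b_{1}(L)+1$.

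Assume that $b_{1}(L_{k})$ can be computed. If it differs from $b_{1}(L)$, then $x_{k}\notin O$. If not, then either $x_{k}\in O$ or the orbit of $x_{k}$ is finite, and we find out which by applying $f$ and $f^{-1}$ repeatedly to $x_{k}$. This decides whether $x_{k}\in O$, a contradiction.
\end{proof}

The smallest application is to a group that is not hyperbolic. It is the model for the construction in \S\ref{Subsec:Fibred}.

\begin{corollary}\label{Cor:OneRelator}
The group $W=\gp{a,z\mid[a,z^{2}az^{-2}]}$ has the form $F_{3}\rtimes\Z$. It is not effectively coherent, and it has a finitely generated free subgroup with undecidable membership problem.
\end{corollary}

\begin{proof}
The group $B=\gp{a,t\mid[a,tat^{-1}]}$ is the HNN extension of $\gp{a,b}\cong\Z^{2}$ in which $tat^{-1}=b$. By Lemma~\ref{Lem:Commute}, it acts on $\Z$ with $a$ acting as $\alpha$ and $t$ as $f$. The edge group $\gp{a}$ acts freely with $M$ orbits, and point stabilizers in $\gp{a,b}$ are cyclic. By Lemma~\ref{Lem:Stabilizers}, point stabilizers in $B$ are finitely generated and free. Theorem~\ref{Thm:Doubling} now applies to $B\ast_{\gp{t}}B'$, and $L=H\ast H'$ is free. This double is a subgroup of $W=B\ast_{t=z^{2}}\gp{z}$, namely the kernel of the map onto $\Z/2$ that kills $B$.

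Map $W$ onto $\Z$ by $a,z\mapsto1$. From the Bass--Serre trees, the kernel meets $B$ in $\Z\ast\Z$, and the whole kernel is $(\Z\ast\Z)\ast\Z$.
\end{proof}

For the membership problem, rank three is the least possible: groups $F_{2}\rtimes\Z$ are $3$-manifold groups, where the problem is decidable \cite{FW16}.

\section{Fibring, quasi-convexity, effective coherence}\label{Sec:Main}

We first carry the construction of \S\ref{Sec:Collatz} into $\Gamma$-limit groups, assuming that $\Gamma$ has a fibred subgroup. We then treat locally quasi-convex $\Gamma$. Finally we show that every coherent cubulated hyperbolic group falls under one of these two cases.

\subsection{Hyperbolic groups with a fibred subgroup}\label{Subsec:Fibred}

Call a family $(E_{i})$ of subgroups of a group $K$ \emph{admissible} if each $E_{i}$ maps onto $\Z$ with finite kernel, and $E_{i}\cap kE_{j}k^{-1}$ is infinite only when $i=j$ and $k\in E_{i}$. We use the \emph{doubles} $D(K;E_{1})=K\ast_{E_{1}=E_{1}'}K'$ and
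\[
D(K;E_{1},E_{2})=\gp{K,K',t\mid e'=e\ \ (e\in E_{1}),\quad t^{-1}e't=e\ \ (e\in E_{2})}.
\]
They are the fundamental groups of graphs of groups in which two vertices are joined by one or two edges.

\begin{lemma}\label{Lem:Double}
Let $\Gamma$ be hyperbolic, let $K$ be a $\Gamma$-limit group, and let $D$ be the double of $K$ along an admissible family of one or two subgroups.
\begin{enumerate}[(i)]
\item $D$ is a $\Gamma$-limit group.
\item If $K$ is hyperbolic, or coherent, then so is $D$.
\item If $D=D(K;E_{1},E_{2})$, then the stabilizer $E(t)$ of the axis of $t$ in the Bass--Serre tree is $F\rtimes\gp{t}$ for a finite subgroup $F\leq E_{1}$, and $(E_{1},E(t))$ is admissible in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use the standard `big powers' argument. Choose $u_{i}$ central and of infinite order in $E_{i}$. Define retractions $\rho_{n}:D\to K$ by $k'\mapsto u_{1}^{n}ku_{1}^{-n}$ and $t\mapsto u_{1}^{n}u_{2}^{-n}$. Writing $g\in D\setminus K$ as a reduced loop, we have
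\[
\rho_{n}(g)=k_{0}u_{i_{1}}^{n}k_{1}u_{i_{2}}^{-n}k_{2}\cdots u_{i_{l}}^{-n}k_{l},
\]
where the $k_{j}$ do not depend on $n$, and $k_{j}\notin E_{i_{j}}$ whenever $i_{j}=i_{j+1}$.

Finite subgroups of $\Gamma$ have bounded order. Hence there is $\nu\geq1$ such that $\nu$-th powers of torsion elements of $\Gamma$ are trivial, and $\nu$-th powers commute in every virtually cyclic subgroup of $\Gamma$. By admissibility, the commutators
\[
[u_{i_{j}}^{\nu},\,k_{j}u_{i_{j+1}}^{\nu}k_{j}^{-1}]\qquad(0<j<l)
\]
are non-trivial. Choose $\psi:K\to\Gamma$ killing none of them. For each $j$, the images of $u_{i_{j}}$ and $k_{j}u_{i_{j+1}}k_{j}^{-1}$ then have infinite order and generate a non-elementary group. A product of large powers of such elements labels a uniform quasi-geodesic \cite[\S2]{Ols93}, so $\psi\rho_{n}(g)\neq1$ for all large $n$. One $\psi$ can be chosen for finitely many $g\in D\setminus K$, and so as to preserve finitely many non-trivial elements of $K$.

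(ii) By admissibility, stabilizers of distinct edges of the Bass--Serre tree have finite intersection. Virtually cyclic subgroups of hyperbolic groups are quasi-convex, so hyperbolicity follows from \cite{BF92}. A finitely generated subgroup of $D$ splits as a finite graph of groups with virtually cyclic edge groups. Its vertex groups are therefore finitely generated, and they embed in $K$. This gives the claim about coherence.

(iii) The axis of $t$ contains the edge with stabilizer $E_{1}$, so its pointwise stabilizer $F$ is a finite subgroup of $E_{1}$. An element reversing the axis would conjugate $t$ into $t^{-1}F$, which the exponent sum of $t$ forbids. All translation lengths are even and that of $t$ is $2$, so $E(t)=F\rtimes\gp{t}$.

If $E_{1}\cap gE_{1}g^{-1}$ is infinite then $g$ fixes the edge above, so $g\in E_{1}$. Every infinite subgroup of $E(t)$ contains an element that translates along the axis. Hence $E(t)\cap gE_{1}g^{-1}$ is always finite, and $E(t)\cap gE(t)g^{-1}$ is infinite only if $g\in E(t)$.
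\end{proof}

\begin{theorem}\label{Thm:Negative}
Let $\Gamma$ be a hyperbolic group with a fibred subgroup $K$. There is a $\Gamma$-limit group $G$, obtained from $K$ by doubling three times, which is not effectively coherent and has a finitely generated subgroup with undecidable membership problem. If $K$ is hyperbolic, or coherent, then so is $G$.
\end{theorem}

\begin{proof}
Let $\phi:K\to\Z$ be an epimorphism whose kernel $N$ is infinite and finitely generated.

\emph{The first double.} Choose $c_{1}\in K$ with $\phi(c_{1})=1$. As an infinite subgroup of $\Gamma$, the group $N$ contains an element $u$ of infinite order. The elements $c_{1}$ and $u$ have no common non-trivial power, so $c_{1}$ sends neither fixed point of $u$ in $\partial\Gamma$ to a fixed point of $u$. The stable translation length of $c_{1}u^{k}$ in $\Gamma$ therefore tends to infinity with $k$. Choose $c_{2}=c_{1}u^{k}$ with translation length different from that of $c_{1}$.

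Let $E_{i}$ be the intersection of $K$ with the maximal elementary subgroup of $\Gamma$ containing $c_{i}$. Then $\phi$ maps $E_{i}$ onto $\Z$ with finite kernel. If $E_{i}\cap kE_{j}k^{-1}$ is infinite for some $k\in K$, then $c_{i}^{m}=kc_{j}^{n}k^{-1}$ for some $m,n\neq0$. Applying $\phi$ gives $m=n$. Translation lengths then give $i=j$, and so $k\in E_{i}$. Thus $(E_{1},E_{2})$ is admissible.

Let $K_{1}=D(K;E_{1},E_{2})$, call its stable letter $b$, and put $a=c_{1}$. Define $\theta:K_{1}\to\Z^{2}$ to be $(\phi,0)$ on both copies of $K$, with $\theta(b)=(0,1)$. Let $\chi_{m,n}$ be $\theta$ followed by $(i,j)\mapsto mi+nj$. If $m\neq0$, then Lemma~\ref{Lem:Stabilizers}, applied to the action by translations through $\chi_{m,n}$, shows that $\ker\chi_{m,n}$ is finitely generated.

\emph{The second double.} By Lemma~\ref{Lem:Double}, the pair $(E_{1},E(b))$ is admissible in $K_{1}$. We have $\theta(E_{1})=\Z\times0$ and $\theta(E(b))=0\times\Z$. Let $K_{2}=D(K_{1};E_{1},E(b))$, with stable letter $p$. For $g\in K_{1}$ with $\theta(g)=(i,j)$, let
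\[
g\ \text{act as}\ \alpha^{i+j},\qquad g'\ \text{act as}\ \alpha^{i}\beta^{j},\qquad p\ \text{act as}\ f.
\]
The second formula defines an action of $K_{1}'$ by Lemma~\ref{Lem:Commute}. If $e\in E_{1}$, then $e$ and $e'$ act in the same way. If $e\in E(b)$ and $\theta(e)=(0,j)$, then $p^{-1}e'p$ acts as $f^{-1}\beta^{j}f=\alpha^{j}$, as does $e$. So we have an action of $K_{2}$ on $\Z$.

Both edge groups have image $\gp{\alpha}$, which has $M$ orbits. A point of $d_{i}+m_{i}\Z$ has stabilizer $\ker\chi_{M,M}$ in $K_{1}$, and its stabilizer in $K_{1}'$ is the copy of $\ker\chi_{M,Mm_{i}/n_{i}}$. By Lemma~\ref{Lem:Stabilizers}, point stabilizers in $K_{2}$ are finitely generated.

\emph{The third double.} By Lemma~\ref{Lem:Double}, $E(p)=F\rtimes\gp{p}$ is admissible in $K_{2}$. The finite group $F\leq E_{1}$ acts on $\Z$ by translations, hence trivially, so the image of $E(p)$ is $\gp{f}$. Theorem~\ref{Thm:Doubling} now applies to $G=D(K_{2};E(p))$. The remaining claims follow from Lemma~\ref{Lem:Double}.
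\end{proof}

\begin{corollary}\label{Cor:FreeByCyclic}
There is a hyperbolic group $F_{30}\rtimes\Z$ which is not effectively coherent and has a finitely generated free subgroup with undecidable membership problem.
\end{corollary}

\begin{proof}
Take for $\Gamma=K$ a hyperbolic group $F_{3}\rtimes\Z$, such as the mapping torus of $x\mapsto y\mapsto z\mapsto xy$ \cite{GSt91,Bri00}. Extend $\phi$ to each double in turn, using the same map on both copies and sending $b$ and $p$ to $1$. Every edge group maps isomorphically to $\Z$. The successive kernels are therefore $F_{3}\ast F_{3}\ast\Z=F_{7}$, then $F_{7}\ast F_{7}\ast\Z=F_{15}$, and finally $F_{15}\ast F_{15}=F_{30}$. By Lemma~\ref{Lem:Stabilizers}, the groups $\ker\chi_{m,n}$ with $m\neq0$ are free, and so are the point stabilizers in $K_{2}$. Hence $L=H\ast H'$ is free.
\end{proof}

\begin{remark}
Let $\Gamma$ be a closed hyperbolic $3$-manifold group. By the subgroup tameness theorem (see \cite[\S1.1]{Lin25}), each finitely generated subgroup is quasi-convex or a virtual fibre. Either alternative can be confirmed by a search that yields a presentation, so $\Gamma$ is effectively coherent. But $\Gamma$ is virtually fibred \cite{Ago13}, so it discriminates a coherent hyperbolic group which is not effectively coherent.
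\end{remark}

\subsection{Locally quasi-convex groups with torsion}

Let $\CC$ be the class of finitely generated groups which are hyperbolic relative to finitely many finitely generated virtually abelian subgroups, and in which every finitely generated subgroup is undistorted. With such peripheral subgroups, a finitely generated subgroup is undistorted if and only if it is relatively quasi-convex \cite[Thms.~1.4, 1.5]{Hru10}. It then has finitely many conjugacy classes of infinite intersections with maximal parabolic subgroups, and is hyperbolic relative to these \cite[Thm.~9.1]{Hru10}.

Thus $\CC$ is closed under passing to finitely generated subgroups, and its members are finitely presented. It contains all finitely generated virtually abelian groups and all locally quasi-convex hyperbolic groups.

The next theorem is close to results of \cite{KMW17} and \cite{Car22}. We include a proof since we need torsion to be allowed and the group to be part of the input.

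\begin{theorem}\label{Thm:Algorithm}
There is an algorithm that, given a finite presentation of a group $G\in\CC$ and a finite set $X\subset G$, computes a presentation of $\gp{X}$ on the generators $X$.
\end{theorem}

\begin{proof}
The group $G$ is automatic \cite{Reb01}. An automatic structure with uniqueness can be found from the presentation, and its normal forms are uniform quasi-geodesics \cite{ECH92}. Kapovich's procedure \cite{Kap96} halts when $\gp{X}$ is rational for this structure, and returns an automaton for it. The construction of Gersten and Short \cite{GSh91} then gives a presentation.

Fix a virtually abelian peripheral structure on $G$; the algorithm does not need to know it. For finitely generated $H\leq G$, let $\delta(H)$ be the number of $H$-conjugacy classes of subgroups $H\cap P$, with $P$ maximal parabolic, which are infinite and of infinite index in $P$. If $\delta(H)=0$, then uniform quasi-geodesics with endpoints in $H$ stay close to $H$ \cite[Thm.~1.9]{Tra19}, so $H$ is rational.

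We generate a recursively enumerable set of \emph{certified} presentations of subgroups of $G$ by three rules.
\begin{enumerate}[(1)]
\item Presentations of rational subgroups, found as above, are certified.
\item Suppose a certified presentation defines a virtually abelian group (a recursively enumerable condition). Then the presentations of its finitely generated subgroups, computed as in \cite{BCRS91}, are certified.
\item Suppose that $\gp{Y\mid S}$ and $\gp{Z\mid T}$ are certified, and that each $z\in Z$ is equal in $G$ to a word $u_{z}$ in $X$ and to a word $v_{z}$ in $Y$. Let $R$ be a finite set of words in $X$ which are trivial in $G$, including the words obtained from $T$ by substituting $u_{z}$ for $z$. Put
\[
\Pi=\gp{X\sqcup Y\mid R,\ S,\ u_{z}=v_{z}\ (z\in Z)}.
\]
If $\gp{X,Y}$ has a certified presentation on $X\sqcup Y$ whose relators are trivial in $\Pi$, then $\gp{X\mid R}$ is certified.
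\end{enumerate}

\emph{Correctness.} Only (3) needs proof. The homomorphism $\gp{Z\mid T}\to\gp{X\mid R}$ is injective, because its composition with the map to $G$ is injective. So $\Pi$ is an amalgam of $\gp{X\mid R}$ and $\gp{Y}$ over $\gp{Z}$, and $\gp{X\mid R}$ embeds in $\Pi$. The last condition in (3) says that $\Pi$ embeds in $G$.

\emph{Termination.} We show by induction on $\delta(H)$ that $H$ has a certified presentation on each finite generating set. Rule (1) covers $\delta(H)=0$. Otherwise we enlarge $H$ as in \cite{MM10}. Let $H\cap P$ be counted by $\delta(H)$. Subgroups of $P$ are separable, so there is a finite-index subgroup $P_{1}\leq P$ containing $H\cap P$ such that all elements of $P_{1}\setminus H$ are as long as we wish. Once they are long enough, Mart\'inez-Pedroza's theorem \cite[Thm.~1.1]{MP09} gives
\[
H_{1}=\gp{H,P_{1}}=H\ast_{H\cap P}P_{1},
\]
and states that every infinite parabolic subgroup of $H_{1}$ is conjugate in $H_{1}$ into $H$ or $P_{1}$. Hence $\delta(H_{1})<\delta(H)$. We have certified presentations of $H_{1}$ by induction, of $P_{1}$ by (1), and of $H\cap P$ by (2). Since $H$ is finitely presented, rule (3) applies with a suitable $R$.
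\end{proof}

It remains to show that $\Gamma$-limit groups lie in $\CC$. We need the following version of the combination theorems of Dahmani \cite{Dah03} and Bigdely--Wise \cite{BW13}, and we follow the method of the latter.

\begin{lemma}\label{Lem:Combination}
Let a finitely generated group $G$ act cocompactly on a bipartite tree $T$, preserving the vertex types $0$ and $1$. Suppose that
\begin{enumerate}[(i)]
\item stabilizers of type $1$ vertices are finitely generated and virtually abelian;
\item for $v$ of type $0$ we have $G_{v}\in\CC$, and the infinite stabilizers of edges at $v$ are maximal virtually abelian subgroups of $G_{v}$, distinct for distinct edges.
\end{enumerate}
Then $G\in\CC$.
\end{lemma}

\begin{proof}
Let $v$ have type $0$. An infinite maximal virtually abelian subgroup of $G_{v}$ is either maximal parabolic or the maximal elementary subgroup containing a loxodromic element. Subgroups of the second kind can be added to the peripheral structure \cite[Cor.~1.7]{Osi06}, as can finite subgroups. So we may identify the edges of $T$ at $v$, equivariantly, with distinct cone vertices of a coned-off Cayley graph $Y_{v}$ of $G_{v}$ which is fine and hyperbolic.

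Take the disjoint union of the $Y_{v}$ and, for each vertex $w$ of type $1$, identify the cone vertices given by the edges at $w$. The resulting connected graph $Y$ is a tree of the graphs $Y_{v}$ joined at cut vertices, so it is fine and hyperbolic. The group $G$ acts on $Y$ cocompactly, with finite edge stabilizers and finitely generated virtually abelian vertex stabilizers. Hence $G$ is hyperbolic relative to the infinite vertex stabilizers \cite{Bow12}.

By \cite{MW11}, a subgroup is relatively quasi-convex if and only if it acts cocompactly on a non-empty, connected, quasi-isometrically embedded subgraph of such a graph. Let $H\leq G$ be finitely generated. It acts cocompactly on a subtree $T_{H}$ containing a vertex of type $0$. Its edge stabilizers are finitely generated, hence so are its vertex stabilizers $H_{v}$. For each $v\in T_{H}$ of type $0$, choose a subgraph $Z_{v}\subset Y_{v}$ witnessing the relative quasi-convexity of $H_{v}$. Add finitely many $H_{v}$-orbits of paths, so that $Z_{v}$ contains the cone vertices given by edges of $T_{H}$. Make these choices $H$-equivariantly.

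The union $Z$ of the $Z_{v}$ is connected and $H$-cocompact. A geodesic of $Y$ between vertices of $Z$ is a concatenation of geodesics in various $Y_{v}$ with endpoints in $Z_{v}$. So $Z$ is quasi-isometrically embedded, and $H$ is relatively quasi-convex.
\end{proof}

We use the following results from \cite{RW19}, which extend Sela's theory to hyperbolic groups with torsion.

\begin{theorem}[Reinfeldt--Weidmann]\label{Thm:RW}
Let $\Gamma$ be hyperbolic and let $G$ be a $\Gamma$-limit group.
\begin{enumerate}[(i)]
\item There is no infinite sequence $G\to G_{1}\to G_{2}\to\cdots$ of proper epimorphisms of $\Gamma$-limit groups.
\item Virtually abelian subgroups of $G$ are finitely generated. Each infinite one lies in a unique maximal virtually abelian subgroup, which is its own normalizer.
\item $G$ splits as a finite graph of groups with finite edge groups and with finite or one-ended vertex groups; call the latter the \emph{factors}. Each factor has a JSJ decomposition. This is a finite graph of groups with infinite virtually abelian edge groups, whose vertex groups are virtually abelian, finite-by-($2$-orbifold group), or \emph{rigid}. Modular automorphisms of $G$ restrict to conjugations on rigid vertex groups.
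\item There are finitely many proper quotients of $G$, all $\Gamma$-limit groups, with the following property. Every homomorphism $G\to\Gamma$, after precomposition with a modular automorphism, either is injective on all factors or passes through one of these quotients.
\end{enumerate}
\end{theorem}

An induction like the one below is used by Andr\'e \cite{And18} to study hyperbolicity of $\Gamma$-limit groups.

\begin{theorem}\label{Thm:Positive}
If $\Gamma$ is hyperbolic and locally quasi-convex, then every $\Gamma$-limit group $G$ lies in $\CC$. In particular $G$ is finitely presented, and is effectively coherent by the algorithm of Theorem~\ref{Thm:Algorithm}.
\end{theorem}

\begin{proof}
By Theorem~\ref{Thm:RW}(i), we may assume that every $\Gamma$-limit group which is a proper quotient of $G$ lies in $\CC$. It suffices to show that each factor $J$ of $G$ lies in $\CC$, since Lemma~\ref{Lem:Combination} then applies to the subdivided tree of the splitting over finite groups. If $J$ embeds in $\Gamma$ we are done, so suppose that it does not.

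Take homomorphisms $\psi_{n}:G\to\Gamma$ such that each non-trivial element is killed by only finitely many of them. After passing to a subsequence, there are modular automorphisms $\tau_{n}$ such that all the $\psi_{n}\tau_{n}$ pass through one proper quotient $\bar G\in\CC$. If an element of a rigid vertex group dies in $\bar G$, then it is killed by every $\psi_{n}\tau_{n}$, hence by every $\psi_{n}$, so it is trivial. Rigid vertex groups thus embed in $\bar G$. They are finitely generated because $J$ and the edge groups are. The other vertex groups are virtually abelian or locally quasi-convex hyperbolic. So all vertex stabilizers of the JSJ tree $T$ of $J$ lie in $\CC$.

We pass to the tree of cylinders \cite{GL11}. For a maximal virtually abelian subgroup $P\leq J$, the \emph{cylinder} of $P$ is the union of the edges of $T$ whose stabilizers lie in $P$. It is connected. Indeed, the stabilizers of two such edges have finite-index subgroups which commute, and hence fix a common point. Each edge between the two is then fixed by an infinite subgroup of $P$, so its stabilizer lies in $P$.

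Form the tree whose type $0$ vertices are the vertices of $T$, whose type $1$ vertices are the non-empty cylinders, and whose edges record incidence. The action of $J$ on it is cocompact. By Theorem~\ref{Thm:RW}(ii), the cylinder of $P$ has stabilizer $P$. The edge joining it to $v$ has stabilizer $J_{v}\cap P$, which is infinite, is maximal virtually abelian in $J_{v}$, and determines $P$. Lemma~\ref{Lem:Combination} gives $J\in\CC$.
\end{proof}

\subsection{Cubulated hyperbolic groups}

By Agol's theorems \cite{Ago13,Ago08}, a cubulated hyperbolic group has a finite-index subgroup which is compact special and residually finite rationally solvable (RFRS). This subgroup is torsion-free and has a finite classifying space. Subgroups of RFRS groups are RFRS. We write $\bt{i}$ for $L^{2}$-Betti numbers, and use the following results.

\begin{enumerate}[(A)]
\item An infinite finitely generated RFRS group with $\bt{1}=0$ has a finite-index subgroup that maps onto $\Z$ with finitely generated kernel \cite[Thm.~5.3]{Kie20}.
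\item Let $\Gamma\neq1$ be finitely generated and RFRS. Suppose that a chain complex of finitely generated free $\Q\Gamma$-modules, in non-negative degrees, becomes exact in degrees $\leq d$ over the Linnell skew field. Then there are a finite-index subgroup $\Gamma_{0}$ and an epimorphism $\chi:\Gamma_{0}\to\Z$ such that it becomes exact in degrees $\leq d$ over both Novikov rings $\widehat{\Q\Gamma_{0}}^{\pm\chi}$ \cite[Thm.~5.2]{Kie20}.
\item A coherent compact special group has $\bt{i}=0$ for all $i\geq2$ \cite[Thm.~1.3 and the paragraph before it]{FLS26}.
\item A finitely generated RFRS group of cohomological dimension at most $2$ with $\bt{2}=0$ is virtually free-by-cyclic, the free group possibly having infinite rank \cite[Thm.~A]{Fis24}.
\item A finitely generated free-by-cyclic group is hyperbolic and locally quasi-convex unless it contains an ascending HNN extension of a non-trivial finitely generated free group \cite[Cor.~1.2]{Lin25}.
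\end{enumerate}

To apply (D) and (E) we must bound the dimension of a coherent group with no fibred subgroup. (For groups all of whose finitely generated subgroups are hyperbolic, Linton proves a related structure theorem in the appendix to \cite{FLS26}.) We say that $A$ is \emph{virtually contained} in $B$ if $A\cap B$ has finite index in $A$.

\begin{lemma}\label{Lem:Ascending}
Let $J=\gp{A,g}$ be an RFRS group, where $A$ is infinite and finitely generated and $gAg^{-1}$ is virtually contained in $A$. Suppose that some homomorphism $J\to\Z$ kills $A$ but not $g$. Then $J$ has a fibred subgroup.
\end{lemma}

\begin{proof}
The subgroup $J_{n}$ generated by $g^{n}$ and the groups $g^{i}Ag^{-i}$, $0\leq i<n$, has index $n$ in $J$. Since $g^{i}Ag^{-i}$ is virtually contained in $A$ for all $i\geq0$, the group $J_{n}$ is generated by elements $h$ for which $A\cap hAh^{-1}$ is infinite. By a theorem of Peterson and Thom \cite[Thm.~5.6]{PT11}, this implies $\bt{1}(J_{n})\leq\bt{1}(A)$. So $n\,\bt{1}(J)\leq\bt{1}(A)<\infty$ for every $n$, and $\bt{1}(J)=0$. Now apply (A). The kernel it provides is infinite, as $J$ is not virtually cyclic.
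\end{proof}

\begin{lemma}\label{Lem:Kernel}
Let $\Gamma\neq1$ be an RFRS group with a finite classifying space and with $\bt{i}(\Gamma)=0$ for all $i\geq2$. There are a finite-index subgroup $\Gamma_{0}$, an epimorphism $\chi:\Gamma_{0}\to\Z$ with kernel $N$, and a finitely generated subgroup $B\leq N$, such that every finitely generated one-ended subgroup of $N$ is virtually contained in an $N$-conjugate of $B$.
\end{lemma}

\begin{proof}
Apply (B) to the dual of a finite free resolution of $\Q$, numbered from the top degree. We obtain $\Gamma_{0}$ and $\chi$ such that this cochain complex is exact in degrees $\geq2$ over both Novikov rings. It is a bounded complex of free modules, so it has a contracting homotopy in those degrees. Hence $H^{i}(\Gamma_{0};U)=0$ for all $i\geq2$ and every module $U$ over either Novikov ring.

Choose $t$ with $\chi(t)=1$, and let $V$ be a left $\Q N$-module. The coinduced module $\mathrm{Coind}\,V$ consists of all series $\sum_{i\in\Z}t^{i}\otimes v_{i}$, and the induced module $\mathrm{Ind}\,V$ of the finite ones. The series with support bounded below, respectively above, form modules $V^{+}$ and $V^{-}$ over the two Novikov rings. Following the approach of \cite{Fis24}, we use the exact sequence
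\[
0\to\mathrm{Ind}\,V\to V^{+}\oplus V^{-}\to\mathrm{Coind}\,V\to0.
\]
With Shapiro's lemma it gives a natural isomorphism $H^{2}(N;V)\cong H^{3}(\Gamma_{0};\mathrm{Ind}\,V)$. As $\Gamma_{0}$ has a finite classifying space, the functor $H^{2}(N;-)$ commutes with direct limits of $\Q N$-modules.

Write $N$ as an increasing union of finitely generated subgroups $N_{j}$. Let $V_{j}$ be the kernel of the augmentation $\Q[N/N_{j}]\to\Q$, and let $\xi_{j}\in H^{1}(N;V_{j})$ be the class of the cocycle $g\mapsto gN_{j}-N_{j}$. Consider the direct system of exact sequences
\[
0\to W_{j}\to\Q N\otimes_{\Q}V_{j}\to V_{j}\to0,
\]
in which the middle term is a free module and maps by $g\otimes v\mapsto gv$. The $V_{j}$ have direct limit zero, hence so do the $W_{j}$, and hence so do the groups $H^{2}(N;W_{j})$. The classes $\xi_{j}$ are compatible, so for some $j$ the connecting homomorphism kills $\xi_{j}$. That is, $\xi_{j}$ is the image of a class with coefficients in a free module. Put $B=N_{j}$.

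If $A\leq N$ is finitely generated and one-ended, then $H^{1}(A;-)$ vanishes on free $\Q A$-modules. So $\xi_{j}$ restricts to zero on $A$, and there is $v\in V_{j}$ with $gB-B=gv-v$ for all $g\in A$. The vector $B-v\in\Q[N/B]$ is fixed by $A$ and has augmentation $1$. Its support is a non-empty finite $A$-invariant subset of $N/B$, so a finite-index subgroup of $A$ fixes a point of $N/B$.
\end{proof}

\begin{theorem}\label{Thm:Equivalence}
For a cubulated hyperbolic group $\Gamma$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\Gamma$ is locally quasi-convex.
\item Every $\Gamma$-limit group is effectively coherent.
\item $\Gamma$ is coherent, and membership is decidable for each finitely generated subgroup of each $\Gamma$-limit group.
\item $\Gamma$ is coherent and has no fibred subgroup.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{Thm:Positive}, (i) implies (ii). It also implies (iii), because an undistorted subgroup of a group with decidable word problem has decidable membership problem. By Theorem~\ref{Thm:Negative}, each of (ii) and (iii) implies (iv).

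Assume (iv). Local quasi-convexity passes to finite-index overgroups, so we may assume that $\Gamma$ is non-trivial, compact special and RFRS. By (C), Lemma~\ref{Lem:Kernel} applies. Let $\Gamma_{0},\chi,N,B$ be as in that lemma, and choose $t$ with $\chi(t)=1$.

We claim that $N$ is locally free. If not, then by the theorems of Grushko and Stallings it has a finitely generated one-ended subgroup. Let $A_{1},\ldots,A_{r}$ be the one-ended factors in a Grushko decomposition of $B$. Every one-ended subgroup of $B$ is conjugate into some $A_{i}$. So every finitely generated one-ended subgroup of $N$ is virtually contained in an $N$-conjugate of some $A_{i}$, and in particular $r\geq1$.

Apply this to the groups $tA_{i}t^{-1}$. For each $i$ we find an index $\pi(i)$ and an element $g_{i}$, with $\chi(g_{i})=1$, such that $g_{i}A_{i}g_{i}^{-1}$ is virtually contained in $A_{\pi(i)}$. Composing around a cycle of $\pi$ gives an index $i$ and an element $g$, with $\chi(g)>0$, such that $gA_{i}g^{-1}$ is virtually contained in $A_{i}$. By Lemma~\ref{Lem:Ascending}, $\Gamma$ has a fibred subgroup. This contradiction proves the claim.

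Since $\Gamma_{0}$ is finitely presented, it is an HNN extension of a finitely generated subgroup of $N$ \cite{BS78}. That subgroup is free, so $\Gamma_{0}$ has cohomological dimension at most $2$. By (D), $\Gamma$ is virtually free-by-cyclic. By Lemma~\ref{Lem:Ascending}, it contains no ascending HNN extension of a non-trivial finitely generated free group. So it is locally quasi-convex by (E).
\end{proof}

\end{document}
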